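\documentclass[11pt]{amsart}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\def\R{\mathbf{R}}
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\F{\mathbf{F}_2}
\def\cS{\mathcal{S}}
\def\cC{\mathcal{C}}
\def\cU{\mathcal{U}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\newcommand{\bt}[1]{b^{(2)}_{#1}}
\begin{document}

\title{Poincar\'e duality and knot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
The purpose of this paper is to show that Poincar\'e duality, together with one obviously necessary condition, characterizes the fundamental groups of compact orientable aspherical $3$-manifolds with non-empty incompressible boundary. The condition is that the group have a $2$-dimensional Eilenberg--MacLane space. In particular, a group $G$ is the group of a non-trivial knot in $S^3$ if and only if it has deficiency one and satisfies $3$-dimensional Poincar\'e duality relative to a subgroup $\Z^2$ which contains a normal generator of $G$.

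Ruberman~\cite{Ru} used isospectral manifolds to obstruct a group from being a $3$-manifold group, and asked for $3$-dimensional Poincar\'e duality groups on which the obstruction might be tried. A conjecture going back to Wall (see~\cite{Wa,H2}) says that every such group, or group pair, comes from a manifold. The analogous statement is true in dimension two~\cite{Ec} and false in dimension four~\cite{O2}. In dimension three it is known for groups of Seifert or fibered type~\cite{Bo1,H2}, and for hyperbolic groups by the recent proof of Cannon's conjecture~\cite{O1}. For pairs with boundary, Kapovich and Kleiner~\cite{KK} proposed to imitate Haken's hierarchy, the obstacle being that no splitting surface was known to exist. We produce one such splitting, and show that the pieces are relatively hyperbolic. The argument depends on the preprint~\cite{O1}, and it does not settle the conjecture for closed manifolds.

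\section{Duality pairs, and their subgroups}
We use the relative homology of Bieri and Eckmann~\cite{BE}. All duality groups and surface groups will be orientable.

\begin{defn}
A {\sl $PD_3$-pair} is a group $G$ with a finite non-empty family $\cS$ of subgroups, such that cap product with a class in $H_3(G,\cS;\Z)$ gives isomorphisms
$$
H^i(G;M)\cong H_{3-i}(G,\cS;M),\qquad H^i(G,\cS;M)\cong H_{3-i}(G;M)
$$
for all modules $M$. It is {\sl realizable} if it is the peripheral system of a compact aspherical $3$-manifold with incompressible boundary. A group is {\sl two-dimensional} if it has an Eilenberg--MacLane complex, not necessarily finite, of dimension at most $2$.
\end{defn}

\begin{theorem}\label{main}
A $PD_3$-pair $(G,\cS)$ is realizable if and only if $G$ is two-dimensional.
\end{theorem}

Necessity is clear, since a $3$-manifold with boundary has a $2$-dimensional spine.

In any $PD_3$-pair, $G$ is one-ended, of type $FP$ and of cohomological dimension $2$. The members of $\cS$ are surface groups, and the double $DG$ is a $PD_3$-group. More generally, duality is preserved by gluing or cutting along surface groups~\cite{BE,Ec}. Write $\partial$ for the $G$-set $\coprod_{S\in\cS}G/S$. By duality,
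$$
H^2(G;\F G)\cong\Delta:=\ker(\F[\partial]\to\F).
$$
The pair is {\sl atoroidal} if every subgroup $\Z^2$ fixes a point of $\partial$, and {\sl acylindrical} if no non-trivial element fixes two points of $\partial$. One subset of a metric space is {\sl near} another if it lies in a bounded neighborhood of it.

We will use the following known results.
\begin{enumerate}
\item[(A)] \cite{KK} Let $\Gamma$ be a $PD_3$-group. The complement of any large neighborhood of a surface subgroup $\Sigma$ has exactly two components which are not near $\Sigma$. A $\Sigma$-invariant set which differs from one of them by a set near $\Sigma$ is called a {\sl half-space}. If $Q<\Gamma$ is one-ended, of type $FP_2$ and of infinite index, then $Q$ acts cocompactly on a subgraph of the Cayley graph whose complementary components are half-spaces for their stabilizers. We call these half-spaces {\sl peripheral}. Their stabilizers make $Q$ into a $PD_3$-pair.
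\item[(B)] \cite{Kr,Ca} Every $PD_3$-pair splits along subgroups $\Z^2$ into pairs which are atoroidal or have an infinite cyclic normal subgroup. The latter are realizable (apply~\cite{Bo1} to the double).
\item[(C)] \cite[Theorem 3.10]{JL} In a locally indicable group of cohomological dimension $2$ with $\bt2=0$, all finitely generated subgroups are of type $FP_2$.
\item[(D)] A hyperbolic $PD_3$-group is realized by a hyperbolic manifold, and so is a $PD_3$-pair with toral boundary which is hyperbolic relative to $\cS$. Indeed, the boundary at infinity is $S^2$ by~\cite{BM,TW}, so that Cannon's conjecture~\cite{O1} applies, together with its relative form~\cite[Corollary 1.4]{GMS}.
\item[(E)] A $PD_3$-group or pair which is split along surface groups is realizable if and only if the pieces are. (Isomorphisms of surface groups come from homeomorphisms, and such splittings of $3$-manifold groups come from embedded surfaces; cf.~\cite{FHS}.)
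\end{enumerate}
We compute the $L^2$-Betti numbers $\bt i(P)$ with coefficients in the algebra $\cU(P)$ of affiliated operators. No non-zero element of $\cU(P)$ is fixed by an infinite subgroup, and $\bt1(P)=0$ implies that $H^1(P;\cU(P))=0$; see~\cite{PT}.

\begin{lemma}\label{dual}
Let $(G,\cS)$ be a $PD_3$-pair, and $P$ an infinite subgroup of $G$.
\begin{enumerate}
\item[(a)] If $P$ has infinite index, then $\bigoplus_{x\in P\backslash\partial}H_2(P_x)\to H_2(P)$ is injective.
\item[(b)] If $\bt1(P)=0$, then $\bt2(P)=0$.
\item[(c)] $2\bt1(G)\ge\sum_{S\in\cS}|\chi(S)|$.
\end{enumerate}
\end{lemma}
\begin{proof}
The kernel in (a) is the image of $H_3(G,\cS;\Z[G/P])\cong H^0(G;\Z[G/P])=0$. For (c), the two neighbors of $H_1(\cS;\cU(G))$ in the exact sequence of the pair have dimension $\bt1(G)$.

For (b), let $M\subset\widehat M$ be the modules induced and coinduced from $\cU(P)$. Since $H_2(\cS;M)\cong H^0(\cS;M)=0$, the group $H_2(P;\cU(P))=H_2(G;M)$ injects into $H_2(G,\cS;M)\cong H^1(G;M)$. As $H^1(G;\widehat M)=0$, it suffices to see that $\widehat M/M$ has no invariants. An invariant is represented by a $P$-equivariant function $u:G\to\cU(P)$ which is locally constant off a neighborhood of $P$. The components of the complement fall into finitely many $P$-orbits. Since $G$ is one-ended, an infinite component has infinite frontier, hence infinite stabilizer, and so $u$ vanishes on it. Thus $u\in M$.
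\end{proof}

\begin{lemma}\label{tori}
If the pair is atoroidal and $G$ is not virtually abelian, then no non-trivial element fixes two points of $\partial$ whose stabilizers are tori.
\end{lemma}
\begin{proof}
The two stabilizers are not commensurable, by Lemma~\ref{dual}(a) applied to their intersection. If they meet, they generate a group of cohomological dimension $2$ with non-trivial center. By~\cite[\S8]{Bi} this has a subgroup of finite index $P=F\times\Z$, with $F$ free of finite rank at least $2$. Now $P$ has infinitely many conjugacy classes of maximal subgroups $\Z^2$, and each has the form $P_x$. So $P\backslash\partial$ is infinite and $P$ has infinite index, which contradicts Lemma~\ref{dual}(a).
\end{proof}

\begin{lemma}\label{nosep}
Suppose that the pair is atoroidal and acylindrical, and that $P<G$ is finitely generated abelian. If the frontier of a set $A\subset G$ is near $P$, then $A$ or its complement is near $P$. In particular, $G$ does not split over $P$.
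\end{lemma}
\begin{proof}
Let $M$ be the module of $\F$-valued functions supported near $P$; it is induced from $P$. It suffices to show that $H^1(G;M)\cong H_2(G,\cS;M)$ vanishes. If $P$ acts freely on $\partial$, then it is cyclic or trivial, and $H_2(G;M)=H_1(\cS;M)=0$ by Shapiro's lemma. Otherwise $P$ fixes one point and acts freely on the rest, and $H_i(\cS;M)\to H_i(G;M)$ is an isomorphism for $i>0$.
\end{proof}

The dimension hypothesis enters only through the next result. The proof is a tower argument in the manner of Howie~\cite{Ho} and Wise~\cite{Wi}.

\begin{proposition}\label{coh}
If $H$ is two-dimensional and $\bt2(H)=0$, then every finitely generated subgroup of $H$ is of type $FP_2$.
\end{proposition}
\begin{proof}
By (C), it is enough to prove that $H$ is locally indicable. The hypotheses pass to a subgroup $K$, because the module induced from $\cU(K)$ embeds in $\cU(H)$. So suppose that $H$ is non-trivial and finitely generated, with finite abelianization. Let $X$ be a simplicial $2$-dimensional $K(H,1)$. Choose a simplicial map to $X$, surjective on $\pi_1$, from a finite connected complex with finite $H_1$, and let $X_0$ be its image. As long as $X_i$ has a connected infinite cyclic cover, lift the map to that cover and let $X_{i+1}$ be the image. The number of vertices increases at each step, so we arrive at an $X_n$ with $b_1(X_n)=0$. Thus $\chi(X_n)\ge1$.

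The vanishing of $H_2(\,\cdot\,;\cU(H))$ passes from a $2$-complex to its subcomplexes. It also passes to an infinite cyclic cover. Indeed, the second homology of the cover lies in a free $\cU(H)[t^{\pm1}]$-module, and $t-1$ acts surjectively on it by the Wang sequence. Hence $H_2(X_n;\cU(H))=0$. Since $\pi_1X_n$ has infinite image in $H$, computing with these coefficients gives $\chi(X_n)\le0$, a contradiction.
\end{proof}

\begin{corollary}\label{abelian}
Let $(G,\cS)$ be two-dimensional, atoroidal and acylindrical. A finitely generated subgroup $P$ of infinite index with $\bt1(P)=0$ is abelian.
\end{corollary}
\begin{proof}
If $P$ is not cyclic, then it is one-ended, and it is of type $FP_2$ by Lemma~\ref{dual}(b) and Proposition~\ref{coh}. Applying (A) in $DG$ makes it a $PD_3$-pair $(P,\mathcal T)$, whose boundary consists of tori by Lemma~\ref{dual}(c). The stabilizer of each point of $\coprod_{T\in\mathcal T}P/T$ fixes a unique point of $\partial$. The classes $[T]$ add up to zero in $H_2(P)$, so by Lemma~\ref{dual}(a) two points determine the same point of $\partial$. Their stabilizers are commensurable, and Lemma~\ref{dual}(a), applied now to $(P,\mathcal T)$, shows that $P$ is virtually $\Z^2$. By acylindricity it fixes a point of $\partial$, and so lies in a torus group.
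\end{proof}

\section{An isoperimetric inequality, and minimal surfaces}
In this section and the next, $(G,\cS)$ is two-dimensional, atoroidal and acylindrical, and $\bt1(G)>0$. Since $G$ is of type $FP_2$, it acts freely and cocompactly on a connected simplicial $2$-complex $Y$ with $H^1(Y;\F)=0$, in which every edge lies in a triangle. We identify mod $2$ cochains with sets of simplices.

\begin{theorem}\label{iso}
There is a constant $C$ such that, for every finite set $\alpha$ of edges, there is a finite set $\alpha'$ with $\delta\alpha'=\delta\alpha$ and $|\alpha'|\le C|\delta\alpha|$.
\end{theorem}

One should think of $\alpha$ as dual to a surface with boundary $\delta\alpha$. We suppose that the theorem fails, and pass to a limit of least area surfaces, as Mosher--Oertel~\cite{MO} and Gabai~\cite{Gab} did with discs. The contradiction is reached at the end of the next section. Our notion of area is a variant of those of Dunwoody~\cite{Du} and Jaco--Rubinstein~\cite{JR}.

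Two edges are {\sl adjacent} if they lie in a triangle, and this makes any set of edges into a graph. A {\sl pattern} is a set $\alpha$ of edges with an interior point marked on each. Write $t(x,y)=1-t(y,x)$ for the distance from $x$ to the point on $xy$. A {\sl corner} at $x$ is a triangle $xyz$ whose edges in $\alpha$ are exactly $xy$ and $xz$. The {\sl energy} of $\alpha$ is
$$
\sum_{xy\in\alpha}-\log\bigl(t(x,y)t(y,x)\bigr)+\sum_{\text{corners}}c\bigl(t(x,y),t(x,z)\bigr),
$$
where $c(s,t)=(s-t)^2+3s+3t$. Note that the partial derivatives of $c$ lie in $[1,5]$. A pattern is {\sl minimal} if no change on finitely many edges which preserves $\delta\alpha$ decreases the pair (size, energy) lexicographically. The marked points of a minimal pattern are critical for the energy, so they stay in a fixed compact subinterval of $(0,1)$.

Among the finite sets which have least size for their coboundary and satisfy $|\alpha|>n|\delta\alpha|$, choose a smallest. Every set with the same size and coboundary is connected, since otherwise a component would be a smaller example. There are thus finitely many such sets, and minimizing energy gives a connected minimal pattern $\alpha_n$. Let $\nu_n$ be the measure which gives mass $1/|\alpha_n|$ to each translate of $\alpha_n$. As $e$ runs over representatives of the orbits of edges, the masses of the sets of patterns through $e$ add up to $1$. After passing to a subsequence, $\nu_n$ therefore converges to a non-zero $G$-invariant measure $\nu$. It is carried by minimal cocycles, because $|\delta\alpha_n|/|\alpha_n|\to0$.

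\begin{defn}
A {\sl wall} is a non-empty connected minimal cocycle. It is infinite, and is the coboundary of two complementary sets of vertices, its {\sl sides}. The {\sl contact} of two patterns is the set of triangles which contain an edge of each. Write $W\to W'$ if the contact of $W$ and $W'$ is infinite, or if each side of $W'$ contains infinitely many edges of $W$. Two walls are {\sl related} if $W\to W'$ or $W'\to W$.
\end{defn}

Disjoint cocycles have empty contact, so the components of a minimal cocycle are walls. Replacing each cocycle by its components turns $\nu$ into an invariant measure $\mu$ on walls. The graphs $\alpha_n$, seen from a uniformly chosen vertex, converge to a $\mu$-random rooted wall, which is therefore unimodular~\cite{AL}.

\begin{lemma}\label{nest}
Unrelated walls are nested: a side of one is disjoint from a side of the other.
\end{lemma}
\begin{proof}
Choose sides $A$ of $W$ and $A'$ of $W'$, each containing only finitely many edges of the other wall. Then $F=A\cap A'$ has finite coboundary and infinite complement, so it is finite. Put $V=\delta(A-A')$ and $V'=\delta(A'-A)$. These cocycles differ from $W$ and $W'$ on finitely many edges. Together they have the same edges as $W$ and $W'$, except that the edges from $F$ to the complement of $A\cup A'$ are lost. By minimality there are no such edges, and neither size has changed.

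Give $V$ and $V'$ the marked points of $W$ and $W'$. An edge from $A-A'$ to $A'-A$ carries two points, and we give $V$ the one nearer to $A-A'$. The total energy does not increase. In a triangle with corners at two different vertices this is because $c$ is increasing; with two corners at one vertex it is because sorting does not increase the sum of the terms $(s-t)^2$. Hence $V$ and $V'$ are minimal too.

Suppose that an edge $xy$, with $x\in A-A'$ and $y\notin A$, has the same marked point in $V$ and $W$. Compare the contributions of a triangle $xyz$ to the derivatives of the two energies with respect to $t(x,y)$. If $z\in F$, the contribution is positive for $V$ and negative for $W$. If $z\notin F$, the two patterns have the same corner, and on its second edge the point of $V$ is at least as near to $A-A'$. The contribution for $V$ is then at least that for $W$, with equality only if those points coincide. Both derivatives vanish, so the edges of $W$ adjacent to $xy$ have the same property as $xy$. By connectedness all edges of $W$ do, and none has an endpoint in $F$. The same holds for $W'$, so $\delta F=\emptyset$ and $F=\emptyset$.
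\end{proof}

\begin{lemma}\label{ends}
Almost every wall has either one end or no isolated end.
\end{lemma}
\begin{proof}
A unimodular random graph with at least three ends has no isolated end~\cite[\S6]{AL}, so we must exclude two ends. For a finite set $\gamma$ of triangles, consider the two-ended walls $W$ such that $\gamma=\delta\beta$ for some $\beta\subset W$ containing exactly one end. By mass transport, for almost every such $W$ there are infinitely many $g\in G$ for which $g\gamma$ has the same property. Write $g\gamma=\delta\beta_g$, where $\beta+\beta_g$ is finite. Then $g$ fixes the class of $\gamma$ in $H^2(G;\F G)=\Delta$. By acylindricity, non-zero elements of $\Delta$ have trivial stabilizer, so $\gamma=\delta\eta$ with $\eta$ finite.

We may replace $\beta+\beta_g$ by $\eta+g\eta$ in $W$, so minimality gives $|\beta+\beta_g|\le2|\eta|$. When $g\gamma$ is far from $\gamma$, the components of $\beta+\beta_g$ which meet $\gamma$ then form a finite subset of $W$ with coboundary $\gamma$. As $W$ is connected, that subset is $\beta$ or $W-\beta$, which is absurd.
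\end{proof}

The next lemma says that the relation $W\to W'$ always becomes a large contact when $W$ is replaced by a finite approximation.

\begin{lemma}\label{contact}
Let $\xi_n$ and $\xi$ be random patterns through an edge $e$, distributed according to $\nu_n$ and $\nu$, and coupled so that $\xi_n\to\xi$. Let $W$ be the component of $\xi$ through $e$, and let $W'$ be an independent $\mu$-random wall through an edge $e'$. On the event $W\to W'$, the size of the contact of $\xi_n$ and $W'$ tends to infinity in probability.
\end{lemma}
\begin{proof}
This is clear where $W$ and $W'$ have infinite contact. Suppose that it fails elsewhere, translate $\xi_n$ back to $\alpha_n$, and pass to a subsequence. We obtain $k$, $a>0$ and $m_n\to\infty$, and for each $n$ a set of walls of measure at least $a|\alpha_n|$, each of which has contact at most $k$ with $\alpha_n$ and has a connected subset of $\alpha_n$ of size $m_n$ on each side.

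For the rest of the proof, vertices and edges are those of the graph $\alpha_n$. Each of these walls yields a {\sl bond}: a minimal disconnecting set of at most $3k$ edges, whose removal leaves two components of size at least $m_n$. The walls whose bonds meet a given vertex have bounded measure.

Look at $\alpha_n$ from an endpoint $x$ of a random bond. A subsequential limit is a wall, with law absolutely continuous with respect to $\mu$, from which finitely many edges have been removed so as to leave at least two components, all infinite. By Lemma~\ref{ends}, the component of $x$ has infinitely many ends. Consequently there is an $R$ such that, for any $M$ and all large $n$, at least half of the bonds are {\sl good} in the following sense. For each endpoint $x$ of the bond, every set of at most $M$ vertices which contains the $R$-ball about $x$ in the complement of the bond has more than $12k$ boundary edges.

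Choose $N\ge a'|\alpha_n|$ good bonds at mutual distances greater than $R$. Here $a'>0$ does not depend on $M$, and we take $M=4/a'$. Removing these bonds leaves more than $N$ components, with at most $6kN$ boundary edges in all. At most $N/2$ components have more than $12k$ boundary edges, and at most $N/4$ have more than $M$ vertices. But each component contains one of the $R$-balls above, and this is a contradiction.
\end{proof}

\section{A subgroup carrying the surfaces}
If $W$ is unrelated to a wall $U$, then by Lemma~\ref{nest} exactly one side of $U$ contains a side of $W$. We say that $W$ lies on that side. Observe that
\begin{equation}\label{sep}
\text{\sl walls which lie on opposite sides of $U$ are unrelated.}
\end{equation}
Indeed, they are nested, and a triangle which meets both also meets $U$.

\begin{lemma}\label{tree}
The set of related pairs of walls has positive measure.
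\end{lemma}
\begin{proof}
Suppose not. For vertices $x,y$ of $Y$, let $d(x,y)$ be the measure of the set of walls separating them. Almost all pairs of walls are nested, so $d$ satisfies the four-point condition, and the vertices span an $\R$-tree $T$ on which $G$ acts. No single cocycle has positive measure, as it is related to itself. The walls separating $x$ from $y$ are therefore parametrized, preserving measure, by the points $p$ of $[x,y]$. For almost every $p$, the sides of the wall are the sets of vertices in the two components of $T-p$.

If $g\ne1$ fixed an arc, it would preserve each cocycle in a set of positive measure through some edge $e$. All of these contain the infinite set $\langle g\rangle e$, so they would be related. Thus arc stabilizers are trivial. If $G$ fixed a point $o$, we would have $[o,x]\cap[o,gx]=\{o\}$ for $g\ne1$. A component of $T-p$ missing $o$ would then contain at most one vertex from each orbit, whereas the sides of a wall are infinite. So the action is non-trivial.

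By the theorem of Rips and Sela, in the form proved by Guirardel~\cite{Gu}, a finitely generated group which acts non-trivially on an $\R$-tree with trivial arc stabilizers either preserves a line or splits over a cyclic (possibly trivial) subgroup. In the first case $G$ is virtually abelian, contrary to $\bt1(G)>0$. The second is excluded by Lemma~\ref{nosep}.
\end{proof}

Given a measurable symmetric relation, call a set {\sl closed} if almost no point of it is related to a set of positive measure outside it, and {\sl connected} if the relation is not null on it and it has only null and conull closed subsets. A relation which is not null has a closed connected set, and an infinite independent sample from a connected set almost surely spans a connected graph~\cite{Ja}. (One replaces the measure by an equivalent probability measure.)

Fix a closed connected set $\cC$ of walls. Up to null sets, its translates are equal or disjoint; let $P$ be its stabilizer. Let $m(e)$ be the measure of the set of walls in $\cC$ through the edge $e$, and put $Z=\{e:m(e)>0\}$.

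\begin{lemma}\label{cocompact}
The set $Z$ is connected and $P\backslash Z$ is finite. Hence $P$ is finitely generated.
\end{lemma}
\begin{proof}
Walls are connected and related walls have non-empty contact, so $Z$ is connected. Call a triangle {\sl singular} for $\cC$ if corners at two different vertices occur in $\cC$ with positive measure.

Suppose that corners at $x$ and $z$ of a triangle $xyz$ occur both in $\cC$ and in a different translate $\cC'$. Choose generic walls of these four kinds. Let $A_x,A_z,A'_x,A'_z$ be their sides containing $x$; none of them contains $z$. By Lemma~\ref{nest} and symmetry we may assume that $A_x\subset A'_x$. Also $A'_x\subset A_z$, since $y\in A_z-A'_x$. But by \eqref{sep}, almost all of $\cC$ lies on one side of a generic wall of $\cC'$. This contradiction shows that a triangle is singular for at most three translates of $\cC$. So the singular triangles for $\cC$ fall into finitely many $P$-orbits.

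The function $m$ takes the same value on two edges of $Z$ in a non-singular triangle, so it takes finitely many values on $Z$. Its sum over $P\backslash Z$ is at most $1$, because the translates of $\cC$ are disjoint.
\end{proof}

The proof of the next lemma uses a device from the theory of cost: sets which touch in many places can be joined cheaply (cf.~\cite{FMW}).

\begin{lemma}\label{cost}
$\bt1(P)=0$.
\end{lemma}
\begin{proof}
If a $P$-invariant random connected graph with vertex set $Z$ has on average $\kappa$ links per fundamental domain, then $\bt1(P)\le\kappa-|P\backslash Z|$ by Gaboriau's inequality~\cite{Ga}. Given $\epsilon>0$, we construct such a graph with $\kappa\le|P\backslash Z|+O(\epsilon)$.

Let $\cD$ be the set of minimal cocycles having a component in $\cC$, with the measure $\nu$. Join points $(\xi,s)$ and $(\xi',s')$ of $\cD\times[0,1]$ if $s<s'$ and there are components $W\subset\xi$, $W'\subset\xi'$ in $\cC$ with $W\to W'$. We call $s$ the level. This relation is connected. Indeed, the indicator of a closed set cannot depend on the level. The components of the cocycles inside and outside the set then give two mutually unrelated sets which cover $\cC$, and one of these must be null.

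Let points arrive in $\{\text{patterns}\}\times[0,1]$ as a Poisson process with intensity $\nu\times ds$ per unit time. Each $e\in Z$ {\sl selects} the first point whose component through $e$ belongs to $\cC$. Over all time, the points in $\cD\times[0,1]$ span a connected graph. There are finitely many orbits of adjacent pairs $e,e'\in Z$. So we can stop at a time $\Lambda$ and choose $L$ such that, for each pair, the following holds with probability greater than $1-\epsilon$: both selections have been made, and they are joined by a path whose levels lie in different intervals $I_j=((j-1)/L,j/L]$.

Now change the process in two ways. Replace the selection condition at $e$, equivariantly, by membership in a set of patterns through $e$ which closely approximates it in $\nu$-measure and has $\nu$-null boundary. Then, over $I_j$, replace $\nu$ by $\nu_{n_j}$, where $1\ll n_1\ll\dots\ll n_L$. All patterns of the new process are finite. Call $e\in Z$ {\sl incident} to a pattern if it lies in a triangle with an edge of the pattern. Make $e$ {\sl active} for the pattern it selects, and also, independently with probability $\epsilon/\Lambda$, for each pattern to which it is incident. For each pattern, link its active edges in a path, in random order. There are fewer links than activations, so on average at most $|P\backslash Z|+O(\epsilon)$ per fundamental domain.

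Couple the new process to the old one, independently over the intervals $I_j$, so that the patterns through a large finite set of edges correspond and are close. Consider a step from $\xi$ to $\xi'$ in one of the paths above, with $W\to W'$ and levels in $I_i$ and $I_j$, $i<j$. By Lemma~\ref{contact}, if $n_i$ is large then the pattern replacing $\xi$ has a large contact with $W'$, with high probability. Since $n_j$ is chosen after $n_i$, we may suppose that the pattern replacing $\xi'$ agrees with $\xi'$ on this contact. As $W'\subset Z$, many edges of $Z$ are incident to both new patterns, and with high probability one is active for both.

Thus adjacent edges $e,e'$ are connected by links with probability at least $1-2\epsilon$. Adding a link between all adjacent pairs which are not gives the required graph.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{iso}]
Since $\bt1(G)>0$, the group $P$ has infinite index, and it is abelian by Corollary~\ref{abelian}. Take a wall contained in $Z$. By Lemma~\ref{nosep}, one of its sides $A$ lies within some distance $r$ of an orbit of $P$. Let $A_R$ be the part of $A$ within distance $r$ of the ball of radius $R$ in $P$. Then $|A_R|$ grows at most polynomially, and there is a $q$ such that the neighbors of $A_R$ in $A$ lie in $A_{R+q}$. Removing $A_R$ from $A$ cannot make the wall smaller, so at least half of the edges of $\delta A_R$ end in $A_{R+q}-A_R$. But $G$ is not amenable, so $|\delta A_R|\ge h|A_R|$ for some $h>0$. Hence $|A_R|$ grows exponentially, a contradiction.
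\end{proof}

\section{Hyperbolic pieces}
Duality converts Theorem~\ref{iso} into a relative isoperimetric inequality. The passage from such an inequality to hyperbolicity goes back to Gersten; compare~\cite{Ma,KiK}.

\begin{proposition}\label{hyp}
A two-dimensional, atoroidal, acylindrical $PD_3$-pair with $\bt1(G)>0$ is realizable.
\end{proposition}
\begin{proof}
Let $J\subset C^2_c(Y;\F)$ be the module of coboundaries of finite cochains. As $G$ has cohomological dimension $2$, $J$ is the kernel of a map from a finitely generated projective module onto $H^2(G;\F G)=\Delta$. Let $X$ be the coned-off Cayley graph, with vertex set $G\sqcup\partial$. Its mod $2$ chains give an exact sequence
$$
0\to Z_1(X)\to C_1(X)\to\Delta\oplus\F G\to0 .
$$
By Schanuel's lemma, $Z_1(X)$ is a direct summand of $J\oplus C_1(X)$. The resulting map $Z_1(X)\to C^2_c(Y)\oplus C_1(X)$ extends over $C_1(X)$, because
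$$
\mathrm{Ext}^1_{\F G}(\Delta,\F G)=H^2(G,\cS;\F G)\cong H_1(G;\F G)=0 .
$$
It therefore increases sizes by at most a constant factor. By Theorem~\ref{iso}, the image of a cycle $z$ in $J\oplus C_1(X)$ is a sum of $O(|z|)$ translates of finitely many generators. Projecting back, we can attach finitely many orbits of $2$-cells to $X$, of perimeter at most $\ell$, so that every mod $2$ cycle $z$ bounds $O(|z|)$ cells.

Each edge lies in finitely many cells, and a smallest filling of a circuit is connected. So each edge lies in finitely many circuits of a given length; that is, $X$ is fine.

To see that $X$ is hyperbolic, take a geodesic triangle of perimeter $p$, with a vertex $x$ on a side $\sigma$ at distance $R$ from the other sides. Let $D_r$ consist of the cells of a smallest filling which meet $B(x,r)$, and put $a_r=|D_{r+\ell}-D_r|$. For $2\ell\le r<R-\ell$, the cycle $\partial D_r$ consists of the segment $\sigma\cap B(x,r)$ and at most $2\ell+\ell a_r$ other edges. These join the ends of the segment, so $2r\le2\ell+\ell a_r$. Hence $|D_r|=O(|\partial D_r|)=O(a_r)$, so that $|D_r|$ grows exponentially and $R=O(\log p)$. A geodesic space whose triangles are sublinearly thin is hyperbolic~\cite{FS}.

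Thus $G$ is hyperbolic relative to $\cS$~\cite{Bo2}. If there are boundary groups of genus at least $2$, double along them. The result is hyperbolic relative to the images of the boundary groups~\cite{Da}, and so relative to the tori alone~\cite[Theorem 2.40]{Os}. Now apply (D) and (E).
\end{proof}

\begin{corollary}\label{genus}
A two-dimensional atoroidal $PD_3$-pair with a boundary group of genus at least $2$ is realizable.
\end{corollary}
\begin{proof}
To each such boundary group, glue a compact hyperbolic manifold with two totally geodesic boundary components, along one of them. (Such manifolds exist in every genus, by~\cite{My} and Dehn filling.) This attaches only $1$-cells and $2$-cells to a $K(G,1)$, so the new pair is two-dimensional. The added manifolds are atoroidal and acylindrical. Hence the new splitting is acylindrical, every $\Z^2$ is conjugate into $G$, and the new pair is atoroidal. It is acylindrical by Lemma~\ref{tori}, and has $\bt1>0$ by Lemma~\ref{dual}(c). Apply Proposition~\ref{hyp} and (E).
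\end{proof}

\section{A splitting surface}
The remaining case is that of a would-be hyperbolic link complement. We find surfaces in an infinite cyclic cover of its double. To make them disjoint we take the boundary of a regular neighborhood, in the spirit of Scott and Swarup.

\begin{proposition}\label{cusped}
A two-dimensional atoroidal $PD_3$-pair $(G,\cS)$ with toral boundary, and with $G$ not virtually abelian, is realizable.
\end{proposition}
\begin{proof}
The pair is acylindrical by Lemma~\ref{tori}. By Proposition~\ref{hyp} we may assume that $\bt1(G)=0$, and then $\bt2(G)=0$ by Lemma~\ref{dual}(b). The image of $H^1(G;\Q)$ in $H^1(\cS;\Q)$ is Lagrangian, so there is a surjection $\varphi:G\to\Z$ which is non-trivial on every boundary torus. Extend it to $\Gamma=DG$ by folding, and let $N$ be the kernel.

Every $\Z^2$ in $\Gamma$ is conjugate into a member of $\cS$, so $N$ contains none. Moreover $N$ is a graph of subgroups of $G$ with cyclic edge groups. It is therefore two-dimensional, and $\bt2(N)=0$ by the Mayer--Vietoris sequence. By Proposition~\ref{coh}, (A) and Corollary~\ref{genus}, every finitely generated one-ended subgroup of $N$ is the group of a compact aspherical $3$-manifold. The image of $[\Gamma]$ in $H_2(N)$, under the Wang sequence, comes from a finitely generated subgroup, which is a free product of such groups and a free group. So this class is the sum of the fundamental classes of surface subgroups $\Sigma_1,\dots,\Sigma_k$ of $N$. In $\Gamma_m=\varphi^{-1}(m\Z)$, it is Poincar\'e dual to $\varphi/m$.

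For a half-space $A$ in the Cayley graph of $\Gamma$, let its {\sl plane} $\dot A$ be a connected subgraph containing $\delta A$, on which the surface group acts cocompactly. Suppose that $\dot A$ is near the complement $B^c$ of a half-space $B$. Then $\delta(A\cap B)$ is near $\dot B$. By (A), after replacing $A$ by $A^c$ if necessary, $A\cap B$ is near $\dot B$. It is then also near $\dot A$: each point of $\dot B$ lies within bounded distance of a point of $B$ of any prescribed depth, and points of large depth lie outside $A$. Hence
\begin{equation}\label{sym}
\text{\sl if $\dot A$ is near $B^c$, then $B$ is near one side of $A$.}
\end{equation}
In particular the relation `$\dot A$ is near one side of $B$' is symmetric. When it fails, we say that $A$ and $B$ {\sl cross}. Planes are one-ended, so crossing planes have infinite intersection, and their surface groups meet non-trivially.

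Choose a half-space for each $\Sigma_i$, and let $\cA$ be the family of their translates, indexed by the cosets $\Gamma_m/\Sigma_i$. Crossing makes $\cA$ into a graph. Let $Q$ be the stabilizer of a component. Since $\varphi$ is bounded on each plane, we can fix $m$ so large that every such $Q$ lies in $N$. The group $Q$ acts cocompactly on the union of the planes of its component, which is connected, so it is finitely generated. In a free splitting of $Q$, each of the surface groups fixes a unique vertex, and crossing ones fix the same vertex. So $Q$ is one-ended, and (A) applies to it.

We claim that if a half-space $B$ crosses no member of the component, then $Q$ is near one side of $B$. This is clear if there is only one member. Otherwise, note that if $\dot A$ is near $B^c$ and $\dot A'$ is near $B$, then $A$ and $A'$ do not cross, by \eqref{sym}. So all the planes are near one side, say $B$, and none is near $B^c$. Those which miss $\dot B$ are contained in $B$. Those which meet $\dot B$ lie in finitely many orbits of its surface group, so they are uniformly near $B$. This proves the claim.

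A peripheral half-space $B$ of $Q$ crosses no member of the component of $Q$, since $Q$ is near $B^c$. It crosses no other member of $\cA$, by the claim, since $\dot B$ is near $Q$. Applying the claim to $B$, we see that no two peripheral half-spaces cross, whether or not they belong to the same component. By~\cite[Theorems 2.5 and 2.8]{SS}, finitely many orbits of non-crossing almost invariant sets over finitely generated subgroups are equivalent to those given by the edges of a tree. So $\Gamma_m$ acts on a tree whose edges correspond to the peripheral half-spaces, and whose edge groups are surface subgroups of $N$.

The vertex groups also lie in $N$. For let $g\in\Gamma_m$, with $\varphi(g)\ne0$. With the sides chosen according to the orientations, Poincar\'e duality says that
$$
\varphi(g)/m=\sum_{A\in\cA}\bigl(1_A(g)-1_A(1)\bigr).
$$
Summing over each $\langle g\rangle$-orbit in $\cA$, we find an $A$ which separates $g^n$ from $g^{-n}$ for all large $n$. Both sequences leave every neighborhood of the corresponding group $Q\subset N$. So they eventually lie in peripheral half-spaces $B_+$ and $B_-$ of $Q$, and these are distinct because $\dot A$ is near $Q$. Thus $\langle g\rangle$ is near neither side of $B_+$, and $g$ fixes no vertex.

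The vertex pairs are therefore two-dimensional and contain no $\Z^2$, so they are realizable by Corollary~\ref{genus}. By (E), $\Gamma_m$ is realizable, and hence so is the pair $G\cap\Gamma_m$. By Thurston's theorem, $G\cap\Gamma_m$ is a lattice in $\mathrm{Isom}(\mathbf H^3)$. By Mostow--Prasad rigidity, so is its torsion-free finite extension $G$. The cusp subgroups are the maximal subgroups which are virtually $\Z^2$, and these are the conjugates of the members of $\cS$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Split the pair as in (B). The pieces are two-dimensional, being subgroups of $G$. Those with an infinite cyclic normal subgroup, which include the virtually abelian ones, are realizable. The others are realizable by Corollary~\ref{genus} or Proposition~\ref{cusped}. Now apply (E).
\end{proof}

\section{Knot groups}
Say that a group has {\sl deficiency one} if it has a finite presentation with one more generator than relations.

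\begin{corollary}\label{knot}
Let $m,l\in G$ generate a subgroup $T\cong\Z^2$. There is a non-trivial knot in $S^3$ with group $G$, peripheral subgroup $T$ and meridian $m$ if and only if
\begin{enumerate}
\item $G$ has deficiency one;
\item $(G,\{T\})$ is a $PD_3$-pair;
\item $m$ normally generates $G$.
\end{enumerate}
The fundamental groups of closed orientable $3$-manifolds are exactly the groups $G/\langle\!\langle m\rangle\!\rangle$ for which the first two conditions hold.
\end{corollary}
\begin{proof}
An irreducible knot exterior with incompressible boundary satisfies (1) and (2), and every closed orientable $3$-manifold contains a knot with such an exterior~\cite{My}. Conversely, (2) gives $\chi(G)=0$, so a presentation complex of deficiency one has the same second Betti number as $G$. Since $G$ has cohomological dimension $2$, that complex is aspherical~\cite[Theorem 2.8]{H1}. Theorem~\ref{main} provides a manifold with torus boundary, which we fill along $m$. If (3) holds, the result is $S^3$ by Perelman's theorem.
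\end{proof}

Kervaire~\cite{Ke} characterized the groups of high-dimensional knots by their homology and a normal generator. Classical knot groups can be described by Artin's braid presentations, but such a presentation already specifies a knot. The conditions of Corollary~\ref{knot} are of Kervaire's kind.

The theorem also restricts the subgroups of any closed example of the sort that Ruberman asked for.

\begin{corollary}
If the fundamental group of a finite aspherical $2$-complex embeds in an orientable $PD_3$-group, then it is the fundamental group of a compact $3$-manifold.
\end{corollary}
\begin{proof}
Apply (A) and Theorem~\ref{main} to its one-ended free factors, and take the boundary sum of the resulting manifolds with a handlebody.
\end{proof}

\begin{remarks}
Two parts of Wall's conjecture remain open. The first is whether the group of a $PD_3$-pair must be two-dimensional. By Theorem~\ref{main}, a pair which is not realizable would have cohomological dimension $2$ and geometric dimension $3$. Our proof would apply to all pairs if Proposition~\ref{coh} held for groups of cohomological dimension $2$, but the tower argument needs an actual $2$-complex. The second is the closed case. By Corollary~\ref{knot}, this is now equivalent to an algebraic drilling problem: is every orientable $PD_3$-group a Dehn filling of a $PD_3$-pair of deficiency one?
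\end{remarks}

\end{document}
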